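\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\usepackage[top=3cm,bottom=2.5cm,left=3cm,right=3cm]{geometry}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}{Question}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\Haus}{\mathcal{H}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\f}{\varphi}
\DeclareMathOperator{\vol}{vol}
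\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\Pf}{Pf}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\rank}{rank}

\title[Minimizing cycles in Grassmannians]{Volume minimizing cycles in Grassmannians:\\ the zonoid section as a calibration}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We use the zonoid section of a random submanifold, introduced by Mathis and Stecconi, as a calibration that needs no orientation. For a random Schubert variety of rectangular type $a\times b$ with $a\ge 2b$, we find the largest width of the zonoid section in the direction of a unit simple vector.

From this we obtain the comass of every higher Pontryagin form on every real Grassmannian, and the planes on which it is attained. The first Pontryagin form, treated by Gluck, Mackenzie and Morgan in 1995, turns out to be the only exceptional one. We also prove that, for $a\ge 2b$, the Grassmannian of $b$-planes in $\F^{a+b}$, where $\F=\R,\CC$ or $\HH$, has least volume in its mod $2$ homology class inside every larger Grassmannian. This confirms a 1993 conjecture of L\^e in that range; the nearly square cases remain open. Finally, we show that the real $(r+2)\times(r+1)$ matrices of rank at most $r$ form an area minimizing cone, which is the borderline case not covered by the theorem of Kerckhove and Lawlor.
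\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Overview}
Let $\F$ be $\R$, $\CC$ or $\HH$, let $\beta:=\dim_\R\F$, and let $G(m,n)$ be the Grassmannian of $n$-planes in $\F^{m+n}$. Its tangent space at $E$ is $\Hom(E,E^\perp)\cong\F^{m\times n}$, and we give it the invariant metric $|A|^2=\tr A^*A$. For $1\le a\le m$ and $1\le b\le n$ we consider the subvarieties
\begin{equation}\label{eq:two}
\begin{aligned}
G(a,b)&:=\{E\in G(m,n) : \F^{n-b}\subset E\subset \F^{n+a}\},\\
\Sigma(a,b)&:=\{E\in G(m,n) : \dim(E\cap K)\ge b\},
\end{aligned}
\end{equation}
where $K\subset\F^{m+n}$ is a fixed subspace of dimension $m-a+b$. The first is a totally geodesic sub-Grassmannian of real dimension $d:=\beta ab$. The second is the dual Schubert variety, of real codimension $d$. When $\F=\R$, a tilde denotes the Grassmannian of oriented planes. This paper is about two related questions.

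\begin{question}\label{q:sub}
Does $G(a,b)$ have least volume in its homology class in $G(m,n)$?
\end{question}

For $\F=\R$ and $(a,b)=(2k,2)$, the natural candidate for a calibration is the $k$-th Pontryagin form. Recall that the \emph{comass} of a form is its maximum on unit simple vectors.

\begin{question}\label{q:pont}
What is the comass of the $k$-th Pontryagin form of a real Grassmannian, and on which planes is it attained?
\end{question}

\subsubsection{What was known}
With integer coefficients, the complex case of Question~\ref{q:sub} follows from Wirtinger's inequality \cite{Fed,HL}, which however says nothing about cycles mod $2$. Gluck, Morgan and Ziller \cite{GMZ} used the Euler form to calibrate $\widetilde G(a,b)\subset\widetilde G(m,b)$ for $b$ even. L\^e \cite{Le} used integral geometry to prove that $G(a,b)\subset G(m,b)$ is minimizing mod $2$. These results are \emph{one-sided}, in the sense that only one side of the rectangle $a\times b$ is enlarged. In the same paper L\^e conjectured that every sub-Grassmannian $G(a,b)\subset G(m,n)$, over each of $\R$, $\CC$ and $\HH$, minimizes volume in its mod $2$ homology class.

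The two-sided problem behaves differently. Gluck, Mackenzie and Morgan \cite{GMM} answered Question~\ref{q:pont} for $k=1$. They found that, once $m,n\ge3$, the first Pontryagin form does not calibrate $\widetilde G(2,2)$, and that its comass depends on the ambient Grassmannian; see also \cite{GG}. To our knowledge, Question~\ref{q:pont} has remained open for every $k\ge2$, and no case of L\^e's conjecture with $m>a\ge2$ and $n>b\ge2$ has been proved.

\subsection{Main results}

\subsubsection{The Pontryagin forms}
Let $\F=\R$. We denote by $p_k$ the $k$-th Pontryagin form of the bundle $E\mapsto E^\perp$ on $G(m,n)$, for the connection induced by the trivial bundle. It vanishes unless $m\ge 2k$ and $n\ge2$. The tautological bundle is covered by exchanging $m$ and $n$.

\begin{mainthm}[Pontryagin forms]\label{thm:pont}
Let $k\ge2$, $m\ge2k$ and $n\ge2$. The comass of $p_k$ on $G(m,n)$ is
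\[
\frac{(2k)!}{(2\pi)^{2k}}.
\]
It is attained on a suitably oriented $4k$-plane $P\subset\Hom(E,E^\perp)$ if and only if there is a $2$-plane $W_0\subset E$ such that $P$ is a complex subspace of $\Hom(W_0,E^\perp)$, where the complex structure is given by the rotation of $W_0$ by a right angle.

In particular, every compact complex subvariety of pure complex dimension $2k$ of the quadric $\widetilde G(m,2)$ minimizes mass in its real homology class in $\widetilde G(m,n)$.
\end{mainthm}

Together with \cite{GMM}, this answers Question~\ref{q:pont} for all $k$.

\subsubsection{Sub-Grassmannians and Schubert varieties}
We call the pair $(a,b)$ \emph{admissible} if $a\ge 2b$, or if $a=b=1$ and $\F\ne\R$. Passing to orthogonal complements exchanges $(a,m)$ with $(b,n)$, so the next statement applies to $b\ge 2a$ as well.

\begin{mainthm}[Minimizing cycles]\label{thm:sub}
Let $(a,b)$ be admissible, and let $m\ge a$ and $n\ge b$ be arbitrary.
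\begin{enumerate}
\item $G(a,b)$ has least volume in its mod $2$ homology class in $G(m,n)$.
\item $\Sigma(a,b)$ has least volume in its mod $2$ homology class in $G(m,n)$.
\item If $\F=\HH$, or if $\F=\R$ and $a,b$ are even, then $G(a,b)$ is calibrated by an invariant form on $G(m,n)$. In the real case the same holds for $\widetilde G(a,b)\subset\widetilde G(m,n)$.
\end{enumerate}
\end{mainthm}

Thus, for each fixed $b$, L\^e's conjecture holds for all but finitely many $a$, in all ambient dimensions. We do not prove the whole conjecture: the two-sided cases with $2\le b\le a<2b$ remain open. Remark~\ref{rem:stop} explains where the argument stops.

\subsubsection{The width of the zonoid section}
Mathis and Stecconi \cite{MS} attach to a random submanifold $Z$ of codimension $d$ in $M$ a field of convex bodies $\zeta(x)\subset\Lambda^dT_x^*M$, its \emph{zonoid section}. The widths of $\zeta$ compute the expected number of points in which $Z$ meets a $d$-dimensional submanifold, and the center of $\zeta$ computes the expected current of $Z$.

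We apply this idea to a random translate of $\Sigma(a,b)$. It meets $G(a,b)$ exactly once, and it meets every homologous cycle at least once. Hence $G(a,b)$ is minimizing as soon as its tangent planes are the directions in which the zonoid is widest. Since the center of the zonoid is a characteristic form, the same estimate also bounds the comass of that form. The estimate reads as follows.

For a real $d$-dimensional subspace $P\subset\F^{m\times n}$ and matrices $U\in\F^{m\times a}$, $W\in\F^{n\times b}$, put
\begin{equation}\label{eq:J}
J(P;U,W):=\left|\det\nolimits_\R\left(P\to\F^{a\times b},\ A\mapsto U^*AW\right)\right|.
\end{equation}
Let $P_0:=\F^{a\times b}\subset\F^{m\times n}$ be the upper left block.

\begin{mainthm}[Largest width]\label{thm:width}
Let $(a,b)$ be admissible and let $U,W$ be independent standard Gaussian matrices. For every real $d$-dimensional subspace $P\subset\F^{m\times n}$,
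\[
\EE J(P;U,W)\le\EE J(P_0;U,W).
\]
If $b\ge2$ and equality holds, then there is a $b$-dimensional subspace $W_0\subset\F^n$ such that every $A\in P$ vanishes on $W_0^\perp$.
\end{mainthm}

\subsubsection{Comment on the proof of Theorem~\ref{thm:width}}
The average over $U$ is estimated one column at a time (Lemma~\ref{lem:onesided}). This is in substance the one-sided estimate of L\^e \cite{Le}, and we also follow her in deducing minimality from a Crofton formula. Zonoids were first associated with Schubert varieties by B\"urgisser and Lerario \cite{BL}; see also \cite{BBLM}.

The new part is the average over $W$. A change of basis in $\F^b$ reduces it to a moment $\EE\det(W^*TW)^{\beta a/2}$, where $T$ is a positive semidefinite matrix of trace $b$ determined by $P$. We prove that this moment is largest when $T$ is a projection (Proposition~\ref{prop:det}). To do so, we show that deleting the smallest positive eigenvalue of $T$ would improve any maximizer of rank greater than $b$. This step rests on a comparison argument for the hypergeometric equation.

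\subsection{Other results}
Theorem~\ref{thm:width} can also be used in flat space. Let
\[
\DD_r:=\{X\in\F^{m\times n}:\rank X\le r\},\qquad 1\le r<\min(m,n).
\]

\begin{mainthm}[Determinantal varieties]\label{thm:cones}
If $(m-r,n-r)$ is admissible, then $\DD_r$ is area minimizing mod $2$. In particular, this holds for the real $(r+2)\times(r+1)$ matrices of rank at most $r$.
\end{mainthm}

Kerckhove and Lawlor \cite{KL} proved that the real variety $\DD_r$ is area minimizing when $m+n-2r\ge4$; see \cite{TTWW} for recent work building on their method. When $m+n-2r=2$ it is not minimizing, because it is a hypersurface whose singular set has codimension $3$ in it \cite{Fed70}. Theorem~\ref{thm:cones} decides the remaining value $m+n-2r=3$. The smallest example is the cone over $(S^1\times S^2)/\Z_2$ in $\R^6$.

\subsection{Structure of the paper}
Section~\ref{sec:zonoids} recalls what we need about zonoids. In Section~\ref{sec:section} we compute the zonoid section of a random Schubert variety. Section~\ref{sec:det} contains the inequality for Gaussian determinants, and Section~\ref{sec:width} the proof of Theorem~\ref{thm:width}. Theorems~\ref{thm:pont} and~\ref{thm:sub} are proved in Section~\ref{sec:main}, and Theorem~\ref{thm:cones} in Section~\ref{sec:cones}.

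\section{Notations}

\begin{itemize}
\item Vector spaces over $\F$ are right vector spaces. Spaces of matrices carry the real scalar product $\operatorname{Re}\tr A^*B$. A matrix is \emph{standard Gaussian} if its real coordinates are independent $N(0,1)$ variables. The word \emph{unitary} means orthogonal, unitary or quaternionic unitary, according to $\F$.
\item If $H$ is Hermitian and positive semidefinite, then $\det H$ is the product of its eigenvalues. Thus $(\det H)^\beta$ is the determinant of $H$ as a real linear map. In particular, $\det(X^*HX)=\det(X^*X)\det H$ for square $X$, and $\det(I+\tau vv^*)=1+\tau|v|^2$.
\item A standard Gaussian $W\in\F^{n\times b}$, with $n\ge b$, has a polar decomposition $W=\widehat W(W^*W)^{1/2}$. The factors are independent and $\widehat W$ is a uniformly distributed orthonormal frame.
\item For subspaces $W_0\subset\F^n$ and $U_0\subset\F^m$, we identify $\Hom(W_0,U_0)$ with the space of matrices that vanish on $W_0^\perp$ and have image in $U_0$. If $\dim U_0=a$ and $\dim W_0=b$, we call it a \emph{product plane}.
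\item If $L$ is a linear map between Euclidean spaces, the smaller of which has dimension $l$, then $\Jac L$ is the product of its $l$ singular values. By the arithmetic-geometric mean inequality,
\begin{equation}\label{eq:amgm}
\Jac L\le\left(\|L\|^2_{\mathrm{HS}}/l\right)^{l/2}.
\end{equation}
\item A real $d$-plane is identified, up to sign, with a unit simple $d$-vector, and vectors are identified with covectors through the metric.
\item A \emph{mod $2$ cycle} is a Lipschitz singular cycle with coefficients in $\Z_2$. Its volume is at least the Hausdorff measure of its image, and our lower bounds hold for the latter.
\end{itemize}

\section{Zonoids}\label{sec:zonoids}

\subsection{Width and nigiro}
Let $Y$ be an integrable random vector in a Euclidean space. The zonoid $\zeta=\EE[0,Y]$ is the convex body with support function $h_\zeta(\xi)=\EE\max\{0,\langle Y,\xi\rangle\}$; see \cite{Vit}. Its \emph{width} and its \emph{nigiro} (the name given in \cite{MS} to twice the center) are
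\[
w_\zeta(\xi):=h_\zeta(\xi)+h_\zeta(-\xi)=\EE|\langle Y,\xi\rangle|,\qquad e(\zeta):=\EE Y.
\]
They satisfy
\begin{equation}\label{eq:nigiro}
\langle e(\zeta),\xi\rangle\le w_\zeta(\xi),
\end{equation}
with equality if and only if $\langle Y,\xi\rangle\ge0$ almost surely.

\subsection{Random translates}
Let $M$ be a compact Riemannian manifold on which a compact Lie group $\Gamma$ acts transitively by isometries. Let $B\subset M$ be a smooth submanifold of codimension $d$ and finite volume, and let $g\in\Gamma$ be Haar distributed. The random submanifold $gB$ need not be the zero set of a random field, so we restate the definition of \cite{MS} in the form that fits this situation.

\begin{definition}\label{def:section}
Given $x\in M$, choose $y\in B$ uniformly, and then $\gamma\in\Gamma$ uniformly subject to $\gamma y=x$. Let $\nu_x\in\Lambda^dT^*_xM$ be the unit conormal of $\gamma B$ at $x$. Its sign comes from a coorientation of $B$ if one is specified, and from a fair coin otherwise. The \emph{zonoid section} of $gB$ is
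\[
\zeta_B(x):=\frac{\vol B}{\vol M}\,\EE[0,\nu_x].
\]
\end{definition}

The Kac--Rice formula for $gB$ is the Poincar\'e formula of Brothers \cite{Bro} and Howard \cite{How}, which we quote in this notation.

\begin{proposition}\label{prop:KR}
For every countably $d$-rectifiable Borel set $C\subset M$,
\[
\EE\#(C\cap gB)=\int_Cw_{\zeta_B(x)}(T_xC)\,d\Haus^d(x).
\]
If $B'\subset M$ is a smooth submanifold of codimension greater than $d$, then $C\cap gB'=\emptyset$ almost surely.
\end{proposition}

\section{The zonoid section of a random Schubert variety}\label{sec:section}

From now on $M=G(m,n)$ and $\Gamma$ is the unitary group of $\F^{m+n}$. The stabilizer of $E$ acts on $T_EM\cong\F^{m\times n}$ by left and right multiplication by unitary matrices. It is transitive on product planes. We write $\Sigma:=\Sigma(a,b)$.

\subsection{Tangent and normal spaces}
The tangent spaces of $G(a,b)$ are product planes, as one sees from \eqref{eq:two}.

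Consider the natural map $E\to\F^{m+n}/K$. If its kernel $E\cap K$ has dimension $j$, then its cokernel has dimension $j+a-b$. The corresponding stratum of $\Sigma$, if not empty, is a submanifold of real codimension $\beta j(j+a-b)$. Let $\Sigma^\circ$ be the stratum $j=b$. It has codimension $d$, and all other strata have codimension at least $d+3$. The tangent space of $\Sigma^\circ$ at $E$ consists of the maps $A\in\Hom(E,E^\perp)$ with $A(E\cap K)\subset E+K$. Hence its normal space is the product plane
\[
\Hom\left(E\cap K,(E+K)^\perp\right).
\]

\begin{lemma}\label{lem:once}
Almost surely, $G(a,b)\cap g\Sigma$ is a single point, which lies in $g\Sigma^\circ$, and the intersection is transverse. If $C$ and $C'$ are the images of mod $2$ cycles homologous to $G(a,b)$ and to $\Sigma$ respectively, then for every $g\in\Gamma$,
\[
C\cap g\Sigma\ne\emptyset\qquad\text{and}\qquad C'\cap gG(a,b)\neq\emptyset.
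\]
\end{lemma}

\begin{proof}
Almost surely $L:=gK\cap\F^{n+a}$ has dimension $b$ and meets $\F^{n-b}$ trivially. Then $E:=\F^{n-b}\oplus L$ is the only intersection point, and $E\cap gK=L$. Suppose that $A$ is tangent to both varieties at $E$. It vanishes on $\F^{n-b}$, and it maps $L$ into $(E+gK)\cap\F^{n+a}=E$. Since $A$ takes values in $E^\perp$, it is zero. This proves transversality.

The Schubert varieties $G(a,b)$ and $\Sigma$ therefore have intersection number $1$ mod $2$. Their classes do not change under $\Gamma$, because the spaces of flags that define them are connected. Two cycles with nonzero intersection number cannot be disjoint.
\end{proof}

\subsection{The width}
For a real $d$-plane $P\subset\F^{m\times n}$ let
\[
N(P):=\EE|\langle P,\Pi\rangle|,\qquad N_0:=N(P_0)>0,
\]
where $\Pi$ is a uniformly distributed product plane. Then $N$ takes the value $N_0$ on all product planes. By Definition~\ref{def:section} and the previous subsection,
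\begin{equation}\label{eq:widths}
w_{\zeta_{\Sigma^\circ}}(P)=\frac{\vol\Sigma}{\vol M}\,N(P),\qquad
w_{\zeta_{G(a,b)}}(P^\perp)=\frac{\vol G(a,b)}{\vol M}\,N(P).
\end{equation}

\begin{lemma}\label{lem:gauss}
If $U,W$ are independent standard Gaussian matrices, then
\[
\frac{N(P)}{N_0}=\frac{\EE J(P;U,W)}{\EE J(P_0;U,W)}.
\]
\end{lemma}

\begin{proof}
The frames $\widehat U$ and $\widehat W$ define a uniform product plane $\Pi$. In these frames the orthogonal projection onto $\Pi$ is $A\mapsto\widehat U^*A\widehat W$, so $|\langle P,\Pi\rangle|=J(P;\widehat U,\widehat W)$. For positive definite $H_1,H_2$ we have
\begin{equation}\label{eq:scale}
J(P;UH_1,WH_2)=(\det H_1)^{\beta b}(\det H_2)^{\beta a}J(P;U,W).
\end{equation}
By the independence of the polar factors, $\EE J(P;U,W)$ is $N(P)$ times a positive constant that does not depend on $P$.
\end{proof}

\section{An inequality for Gaussian determinants}\label{sec:det}

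Throughout this section $(a,b)$ is admissible and
\[
\mu:=\beta a/2\ge1,\qquad D:=\mu b.
\]
For a positive semidefinite Hermitian matrix $T$ of any size $n$, and a standard Gaussian $W\in\F^{n\times b}$, put
\[
Z(T):=\EE\det(W^*TW)^\mu.
\]
This is a continuous symmetric function $Z(t_1,\dots,t_n)$ of the eigenvalues of $T$. It is homogeneous of degree $D$ and does not change when zero eigenvalues are deleted. It is smooth where all $t_i$ are positive, since there it is the integral of $\det(W^*W)^\mu$ against a Gaussian density that depends smoothly on the $t_i$.

\begin{proposition}\label{prop:det}
If $\tr T=b$, then $Z(T)\le Z(I_b)$. If $b\ge2$, equality holds only when $T$ is an orthogonal projection of rank $b$.
\end{proposition}

The proof is given in Subsection~\ref{sub:proofdet}, after two lemmas. In both of them $q>b\ge2$ are integers,
\[
\alpha:=\beta b/2,\qquad\delta:=\beta(q-b)/2,
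\]
and $\eta$ is a random variable with the $\mathrm{Beta}(\alpha,\delta)$ distribution. Note that $\EE\eta=b/q$.

\subsection{A moment of the Beta distribution}
The next lemma is the only place where we use the full strength of the condition $a\ge2b$.

\begin{lemma}\label{lem:beta}
$\EE(1-\eta)^\mu>(1-1/q)^D$.
\end{lemma}

\begin{proof}
We must show that $\|1-\eta\|_{L^\mu}>(1-1/q)^b$. Since $\mu\ge\beta b$, it is enough to do so with $\beta b$ in place of $\mu$. We have
\[
\EE(1-\eta)^{\beta b}=\prod_{i=0}^{\beta b-1}\frac{\delta+i}{\alpha+\delta+i}
=\prod_{i=0}^{\beta b-1}\left(1-\frac b{q+2i/\beta}\right)
\ge\prod_{j=0}^{b-1}\left(1-\frac b{q+2j}\right)^\beta.
\]
So the lemma follows from
\begin{equation}\label{eq:num}
\prod_{j=0}^{b-1}\frac{q+2j}{q-b+2j}<\left(\frac q{q-1}\right)^{b^2}.
\end{equation}

We first reduce \eqref{eq:num} to the case $q=b+1$. Put $c_{ij}:=2j-i$ for $0\le i,j\le b-1$. The logarithm of the left hand side is $\sum_{i,j}\int_{q-1}^q(s+c_{ij})^{-1}ds$. Hence \eqref{eq:num} is equivalent to
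\[
\int_{q-1}^q\frac{\psi(s)}{s^2}\,ds>0,\qquad\text{where }\ \psi(s):=\sum_{i,j}\frac{c_{ij}\,s}{s+c_{ij}}.
\]
The function $\psi$ is nondecreasing on $[b,\infty)$, because $\psi'(s)=\sum c_{ij}^2(s+c_{ij})^{-2}$. If the integral is positive for $q=b+1$, then $\psi(b+1)>0$, so the integral is positive for all larger $q$.

For $q=b+1$, the claim is that $R_b<e^{f(b)}$, where
\[
R_b:=\prod_{j=0}^{b-1}\frac{b+1+2j}{1+2j},\qquad f(x):=x^2\log(1+1/x).
\]
We have $R_2=5<(3/2)^4$ and $R_3=64/5<(4/3)^9$. Moreover,
\[
\frac{R_{b+2}}{R_b}=\frac{3(3b+1)(3b+5)}{(2b+1)(2b+3)}=3\,\frac{9(b+1)^2-4}{4(b+1)^2-1}<\frac{27}4.
\]
From $\log(1+1/x)\ge2/(2x+1)$ we get $f'(x)\ge1-\frac1{(2x+1)(x+1)}$. Thus, for $b\ge2$,
\[
f(b+2)-f(b)\ge2-\int_2^4\frac{dx}{(2x+1)(x+1)}=2-\log\frac{27}{25}>\log\frac{27}4,
\]
the last inequality being $e^2>7.29$. The claim follows by induction in steps of two.
\end{proof}

\subsection{Varying one eigenvalue}
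For $x\ge0$ define
\[
z(x):=\EE\left(1-(1-x)\eta\right)^\mu,\qquad\f(x):=z(x)^{1/D}.
\]
These functions are positive and continuous on $[0,\infty)$, and smooth with positive derivative on $(0,\infty)$. Let $W\in\F^{q\times b}$ be standard Gaussian. The squared norm of the last row of $\widehat W$ is distributed as $\eta$. Therefore the polar decomposition gives
\begin{equation}\label{eq:zZ}
Z(\underbrace{1,\dots,1}_{q-1},x)=Z(I_q)\,z(x).
\end{equation}

\begin{lemma}\label{lem:tangent}
For every $x\in(0,1]$ we have $\f(x)-x\f'(x)<\f(0)$.
\end{lemma}

\begin{proof}
By Euler's integral formula, $z(x)={}_2F_1(-\mu,\alpha;\alpha+\delta;1-x)$. The hypergeometric equation reads $\LL z=0$, where
\[
\LL:=x(1-x)\frac{d^2}{dx^2}+\big((\mu-\alpha-1)x-(\delta+\mu-1)\big)\frac d{dx}+\alpha\mu.
\]
For $c>0$ put $\ell_c(x):=(1+cx)^D$ and $\rho_c:=\ell_c/z$. Put also $c_1:=1/(q-1)$.

\smallskip
\noindent\emph{Step 1. If $0<c\le c_1$, there is $x_1\in[0,1]$ such that $\rho_c'>0$ on $(0,x_1)$ and $\rho_c'<0$ on $(x_1,1)$.}

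We have $\LL\ell_c=(1+cx)^{D-2}Q(x)$, where
\[
Q(x)=D(D-1)c^2x(1-x)+Dc(1+cx)\big((\mu-\alpha-1)x-(\delta+\mu-1)\big)+\alpha\mu(1+cx)^2.
\]
The coefficient of $x^2$ in $Q$ is $-c^2(D-\mu)(D+\alpha)$, which is negative since $b\ge2$. Using $D(\alpha+\delta)=\alpha\mu q$ we find
\[
Q(1)=\alpha\mu(1+c)\big(1-(q-1)c\big)\ge0.
\]
By strict concavity, there is $x_0\in[0,1]$ such that $Q<0$ on $(0,x_0)$ and $Q>0$ on $(x_0,1)$.

Let $\kappa(x):=x^{1-\delta-\mu}(1-x)^{\alpha+\delta}$, so that $x(1-x)\kappa'/\kappa$ is the coefficient of $d/dx$ in $\LL$. The weighted Wronskian $\Psi:=\kappa\,(z\ell_c'-z'\ell_c)=\kappa z^2\rho_c'$ satisfies
\[
\Psi'=\frac{\kappa\,(z\,\LL\ell_c-\ell_c\,\LL z)}{x(1-x)}=\frac{\kappa z\,(1+cx)^{D-2}}{x(1-x)}\,Q\qquad\text{on }(0,1).
\]
So $\Psi$ is strictly decreasing on $(0,x_0)$ and strictly increasing on $(x_0,1)$. It tends to $0$ as $x\to1$, because $\kappa(1)=0$. Hence $\Psi$ is first positive and then negative, where either interval may be empty. This proves Step 1.

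\smallskip
\noindent\emph{Step 2. We have $\rho_{c_1}(x)>1/z(0)$ for all $x\in(0,1]$.}

Note that $\rho_c(0)=1/z(0)$ for every $c$. Lemma~\ref{lem:beta} says that $\rho_{c_1}(1)=(q/(q-1))^D>1/z(0)$. By Step 1, either $x\le x_1$ and $\rho_{c_1}(x)>\rho_{c_1}(0)$, or $x>x_1$ and $\rho_{c_1}(x)\ge\rho_{c_1}(1)$.

\smallskip
\noindent\emph{Step 3. Conclusion.}

Fix $x\in(0,1]$ and put $\lambda:=\f(x)-x\f'(x)$. We may assume that $\lambda>0$. With $c:=\f'(x)/\lambda>0$, the tangent line to $\f$ at $x$ is $y\mapsto\lambda(1+cy)$. Therefore
\[
\rho_c(x)=\lambda^{-D},\qquad\rho_c'(x)=0,
\]
and we have to prove that $\rho_c(x)>1/z(0)$. If $c\ge c_1$, then $\rho_c(x)\ge\rho_{c_1}(x)$ and Step 2 applies. Suppose that $c<c_1$. Since $\f(1)=1$ and $\f'(1)=1/q$, the value $x=1$ would give $c=c_1$. So $x<1$. By Step 1, the critical point $x$ is $x_1$, and hence $\rho_c(x)>\rho_c(0)$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:det}}\label{sub:proofdet}
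If $b=1$, then $Z(t)=\EE(\sum t_i|w_i|^2)^\mu$ is convex, because $\mu\ge1$. Its maximum on the simplex $\sum t_i=1$ is attained at a vertex, as claimed.

Let $b\ge2$ and $n\ge b$. Take any maximizer of $Z$ on the simplex $\{t_i\ge0,\ \sum t_i=b\}$, and let $t_1\ge\dots\ge t_q>0$ be its nonzero entries. We have $q\ge b$, since otherwise $Z(t)=0$. If $q=b$, then $Z(t)=(t_1\cdots t_b)^\mu Z(I_b)$, which forces $t_1=\dots=t_b=1$. It remains to rule out $q>b$.

\subsubsection{A mixture formula}
Assume that $q>b$. Put $t':=(t_1,\dots,t_{q-1})$ and $T':=\diag(t')$. Split a standard Gaussian $q\times b$ matrix into its first $q-1$ rows $W'$ and its last row $v^*$. Write the polar decomposition as $W'=VR$, so that $V$, $R$ and $v$ are independent. With $e:=R^{-1}v/|R^{-1}v|$, we have for $\tau\ge0$
\[
\det(W'^*T'W'+\tau vv^*)=\det(V^*T'V)\,(\det R)^2\left(1+\tau\,|R^{-1}v|^2\,e^*(V^*T'V)^{-1}e\right).
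\]
The law of $V$ is invariant under right multiplication by unitary matrices. So, conditionally on $R$ and $v$, we can replace $e$ by the first basis vector $e_1$. Put $s(V):=e_1^*(V^*T'V)^{-1}e_1$. The case $T'=I$ of the last display shows that
\[
\EE\left\{(\det R)^{2\mu}\left(1+x|R^{-1}v|^2\right)^\mu\right\}=Z(1,\dots,1,x).
\]
Combining this with \eqref{eq:zZ}, we obtain
\begin{equation}\label{eq:mixture}
Z(t',\tau)=\int\f\big(\tau s(V)\big)^D\,d\sigma(V),
\end{equation}
where $\sigma$ is the measure with density $Z(I_q)\det(V^*T'V)^\mu$ with respect to the law of $V$. Since $t_qI\le V^*T'V\le t_1I$, we have $1/t_1\le s(V)\le1/t_q$.

\subsubsection{Deleting the smallest eigenvalue}
Let $\Phi:=Z^{1/D}$, which is homogeneous of degree one. Put $x:=t_qs(V)\in(0,1]$. We differentiate \eqref{eq:mixture} at $\tau=t_q$, and then use Lemma~\ref{lem:tangent} and H\"older's inequality:
\begin{align*}
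\Phi(t)-t_q\,\partial_q\Phi(t)
&=\Phi(t)^{1-D}\int\f(x)^{D-1}\big(\f(x)-x\f'(x)\big)\,d\sigma\\
&<\Phi(t)^{1-D}\int\f(x)^{D-1}\f(0)\,d\sigma
\le\left(\int\f(0)^D\,d\sigma\right)^{1/D}=\Phi(t',0).
\end{align*}
On the other hand, $t$ maximizes $\Phi$ on an open face of the simplex. So $\partial_1\Phi(t)=\dots=\partial_q\Phi(t)$, and by Euler's identity the common value is $\Phi(t)/b$. We conclude that
\[
\Phi\left(\frac b{b-t_q}\,t',0\right)=\frac b{b-t_q}\,\Phi(t',0)>\Phi(t).
\]
The point on the left lies in the simplex, so this contradicts the maximality of $t$.\qed

\section{The largest width}\label{sec:width}

\subsection{The one-sided estimate}
Let $g_i$ be a standard Gaussian vector in $\F^i$ and let $G\in\F^{a\times a}$ be standard Gaussian. By the Gram--Schmidt process,
\begin{equation}\label{eq:Ca}
C_a:=\prod_{i=1}^a\EE|g_i|^{\beta b}=\EE\det(G^*G)^{\beta b/2}.
\end{equation}
The next lemma holds for all $a$ and $b$. It goes back in substance to \cite{Le}, and we include a proof for completeness.

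\begin{lemma}\label{lem:onesided}
Let $P'\subset\F^{m\times b}$ be a real subspace of dimension $\beta ab$, and let $U\in\F^{m\times a}$ be standard Gaussian. Then
\[
\EE\left|\det\nolimits_\R\left(P'\to\F^{a\times b},\ A\mapsto U^*A\right)\right|\le C_a.
\]
\end{lemma}

\begin{proof}
We argue by induction on $a$, the case $a=0$ being trivial. Write $U=(U',u)$, where $u$ is the last column, and let $L_u\colon P'\to\F^{1\times b}$ be the map $A\mapsto u^*A$. If $L_u$ is not onto, the determinant vanishes. Otherwise $\ker L_u$ has dimension $\beta(a-1)b$, and the absolute value of the determinant is
\[
\Jac L_u\cdot\left|\det\nolimits_\R\left(\ker L_u\to\F^{(a-1)\times b},\ A\mapsto U'^*A\right)\right|.
\]
Since $U'$ is independent of $u$, it suffices to prove that $\EE\Jac L_u\le\EE|g_a|^{\beta b}$.

Let $(A_j)$ be an orthonormal basis of $P'$ over $\R$, and put $S:=\frac1{\beta b}\sum_jA_jA_j^*$. Then $\tr S=a$ and $\|L_u\|_{\mathrm{HS}}^2=\beta b\,u^*Su$. On the whole of $\F^{m\times b}$, the map $A\mapsto u^*A$ has squared Hilbert--Schmidt norm $\beta b|u|^2$. Hence $0\le S\le I$. It follows that $S$ is a convex combination of orthogonal projections of rank $a$. By \eqref{eq:amgm},
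\[
\EE\Jac L_u\le\EE(u^*Su)^{\beta b/2}.
\]
When $S$ is a projection of rank $a$, the right hand side equals $\EE|g_a|^{\beta b}$. If $\beta b\ge2$, it is a convex function of $S$ and we are done. If $\beta b=1$, then $S$ is itself the orthogonal projection onto $P'\subset\R^m$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:width}}
Let $A_1,\dots,A_d$ be an orthonormal basis of $P$ over $\R$, and put
\[
T:=\frac1{\beta a}\sum_{j=1}^dA_j^*A_j.
\]
This is a positive semidefinite $n\times n$ matrix of trace $b$. We claim that for every fixed $W$,
\begin{equation}\label{eq:givenW}
\EE_U J(P;U,W)\le C_a\det(W^*TW)^\mu.
\end{equation}

Put $H:=W^*TW$. If $Hx=0$ for some $x\ne0$, then $AWx=0$ for all $A\in P$. In this case the map in \eqref{eq:J} is not onto, and $J=0$. Otherwise let $W_1:=WH^{-1/2}$. By \eqref{eq:scale},
\[
J(P;U,W)=(\det H)^\mu J(P;U,W_1).
\]
The map $L\colon P\to\F^{m\times b}$, $A\mapsto AW_1$, satisfies
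\[
\|L\|^2_{\mathrm{HS}}=\beta a\tr(W_1^*TW_1)=\beta ab=d,
\]
so $\Jac L\le1$ by \eqref{eq:amgm}. If $L$ is not injective, then again $J=0$. If it is injective, then $J(P;U,W_1)$ is $\Jac L$ times the absolute determinant in Lemma~\ref{lem:onesided} for $P':=L(P)$. This proves \eqref{eq:givenW}.

Now average over $W$ and apply Proposition~\ref{prop:det}:
\[
\EE J(P;U,W)\le C_aZ(T)\le C_aZ(I_b).
\]
If $G$ and $G'$ are the upper square blocks of $U$ and $W$, then
\[
J(P_0;U,W)=\det(G^*G)^{\beta b/2}\det(G'^*G')^\mu.
\]
By \eqref{eq:Ca}, its expectation is $C_aZ(I_b)$, which proves the inequality. If $b\ge2$ and equality holds, then $T$ is the orthogonal projection onto a $b$-dimensional subspace $W_0$. Every $A_j$ vanishes on $\ker T=W_0^\perp$.\qed

\section{Main results}\label{sec:main}

By Lemma~\ref{lem:gauss} and Theorem~\ref{thm:width}, for admissible $(a,b)$ we have
\begin{equation}\label{eq:N}
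N(P)\le N_0\qquad\text{for every real $d$-plane }P\subset\F^{m\times n}.
\end{equation}

\subsection{Minimizing cycles}

\begin{proof}[Proof of Theorem~\ref{thm:sub}]
Apply Proposition~\ref{prop:KR} to $C=G(a,b)$ and $B=\Sigma^\circ$. By Lemma~\ref{lem:once} and \eqref{eq:widths},
\begin{equation}\label{eq:one}
1=\frac{\vol\Sigma\cdot\vol G(a,b)}{\vol M}\,N_0.
\end{equation}

(1) Let $C$ be the image of a mod $2$ cycle homologous to $G(a,b)$. It meets $g\Sigma$ for every $g$, and almost surely it misses the strata of $g\Sigma$ of codimension greater than $d$. Using \eqref{eq:N} and \eqref{eq:one}, we get
\[
1\le\EE\#(C\cap g\Sigma^\circ)=\frac{\vol\Sigma}{\vol M}\int_CN(T_xC)\,d\Haus^d(x)\le\frac{\Haus^d(C)}{\vol G(a,b)}.
\]

(2) Let $C'$ be the image of a mod $2$ cycle homologous to $\Sigma$, and let $d':=\dim M-d$. In the same way,
\[
1\le\EE\#(C'\cap gG(a,b))=\frac{\vol G(a,b)}{\vol M}\int_{C'}N\big((T_xC')^\perp\big)\,d\Haus^{d'}(x)\le\frac{\Haus^{d'}(C')}{\vol\Sigma}.
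\]

(3) Under the stated hypotheses, the map $X\mapsto H_1XH_2$ of $\F^{a\times b}$ has nonnegative real determinant for all square matrices $H_1,H_2$. Over $\R$ this determinant is $(\det H_1)^b(\det H_2)^a$, and over $\HH$ the general linear groups are connected. So a fixed orientation of $\F^{a\times b}$ induces an orientation of every product plane, independent of the choice of frames. For the same reason, $\langle\Pi,\Pi'\rangle\ge0$ for any two product planes with these orientations.

This orients $G(a,b)$ and coorients $\Sigma^\circ$. The nigiro $e(\zeta_{\Sigma^\circ})$ is then a $\Gamma$-invariant form on the symmetric space $M$, hence it is closed. By \eqref{eq:nigiro}, \eqref{eq:widths}, \eqref{eq:N} and \eqref{eq:one}, the form
\[
\vol G(a,b)\cdot e(\zeta_{\Sigma^\circ})
\]
is at most $1$ on unit simple vectors and equals $1$ on product planes. So it calibrates $G(a,b)$. In the real case its pull-back to the double cover calibrates $\widetilde G(a,b)$.
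\end{proof}

\subsection{The Pontryagin forms}
We identify $p_k$ with a multiple of the nigiro by a direct computation. For the Euler form, Gaussian representations of this kind are due to Nicolaescu \cite{Nic}; see also \cite{MS}.

\begin{proof}[Proof of Theorem~\ref{thm:pont}]
Take $\F=\R$ and $(a,b)=(2k,2)$. This pair is admissible because $k\ge2$. Let $\theta$ be the $m\times n$ matrix of coordinate $1$-forms on $T_EM=\R^{m\times n}$. Up to a sign, which plays no role, the curvature matrix of the bundle $E\mapsto E^\perp$ is $\Omega=\theta\wedge\theta^T$. Thus
\[
p_k=(2\pi)^{-2k}\sum_{|I|=2k}\det\Omega_{II},
\]
where the sum runs over the principal minors of order $2k$.

Let $u_1,\dots,u_{2k}$ and $w_1,w_2$ be the columns of independent standard Gaussian matrices $U$ and $W$. Consider the random simple covector
\[
Y:=\bigwedge_{i=1}^{2k}(u_i^T\theta w_1)\wedge\bigwedge_{i=1}^{2k}(u_i^T\theta w_2),
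\]
for which $|\langle Y,P\rangle|=J(P;U,W)$. For fixed $U$, Wick's formula gives $\EE\bigwedge_i(u_i^T\theta w_1)=\Pf(U^T\Omega U)$. Since $w_1$ and $w_2$ are independent, we get $\EE Y=\EE\det(U^T\Omega U)$. The maximal minors of $U$ are orthogonal in $L^2$ and have second moment $(2k)!$. So the Cauchy--Binet formula yields
\begin{equation}\label{eq:EY}
\EE Y=(2k)!\sum_{|I|=2k}\det\Omega_{II}=(2k)!\,(2\pi)^{2k}\,p_k.
\end{equation}

Let $G$ and $G'$ be the upper square blocks of $U$ and $W$. We have $\EE(\det G)^2=(2k)!$ and
\[
\EE(\det G')^{2k}=\EE|g_1|^{2k}\,\EE|g_2|^{2k}=(2k-1)!!\cdot2^kk!=(2k)!.
\]
Hence $\EE J(P_0;U,W)=((2k)!)^2$. By \eqref{eq:EY} and Theorem~\ref{thm:width},
\[
|\langle p_k,P\rangle|\le\frac{\EE J(P;U,W)}{(2k)!\,(2\pi)^{2k}}\le\frac{(2k)!}{(2\pi)^{2k}},
\]
and equality requires that $P\subset\Hom(W_0,E^\perp)$ for some $2$-plane $W_0\subset E$.

It remains to compute $p_k$ on such a subspace. We may take $W_0=\R^2$. Let $x$ and $y$ be the first two columns of $\theta$, so that $\omega=\sum_ix_i\wedge y_i$ is the K\"ahler form of $\Hom(W_0,E^\perp)$. On this subspace
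\[
Y=(\det G')^{2k}\bigwedge_i(u_i^Tx)\wedge\bigwedge_i(u_i^Ty).
\]
Taking expectations and using \eqref{eq:EY}, we find that $p_k$ restricts to
\[
\frac{(2k)!}{(2\pi)^{2k}}\sum_{|I|=2k}x_I\wedge y_I=(-1)^k\,\frac{(2k)!}{(2\pi)^{2k}}\cdot\frac{\omega^{2k}}{(2k)!}.
\]
By Wirtinger's inequality, $\omega^{2k}/(2k)!$ has comass $1$, attained exactly on the complex subspaces of complex dimension $2k$. These exist because $m\ge2k$. This proves the first two assertions.

The tangent spaces of $\widetilde G(m,2)\subset\widetilde G(m,n)$ are of the form $\Hom(W_0,E^\perp)$, and the complex structure above is that of the quadric. So a fixed multiple of the closed form $p_k$ calibrates all its complex subvarieties of dimension $2k$. The last assertion follows \cite{HL}.
\end{proof}

\begin{remark}\label{rem:stop}
Some restriction on $(a,b)$ is needed for this method. Take $\F=\R$ and $a=b=2$. Then Proposition~\ref{prop:det} fails, since $Z(\frac23I_3)=\frac43Z(I_2)$. Theorem~\ref{thm:width} fails too when $m,n\ge3$, for otherwise the proof above would show that $p_1$ calibrates $\widetilde G(2,2)$, contrary to \cite{GMM}. This does not disprove L\^e's conjecture for $G(2,2)$.
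\end{remark}

\section{Determinantal varieties}\label{sec:cones}

Let $a:=m-r$ and $b:=n-r$. In flat space, the role of the random sub-Grassmannian is played by the translates of a random product plane.

\begin{proof}[Proof of Theorem~\ref{thm:cones}]
Let $\mathbb B\subset\F^{m\times n}$ be a ball centered at the origin. Let $C$ be a compactly supported rectifiable chain mod $2$ with the same boundary as $\DD_r\cap\mathbb B$. We have to show that $\vol C\ge\vol(\DD_r\cap\mathbb B)$.

Fix a product plane $\Pi$, and let $\pi$ be the orthogonal projection onto $\Pi^\perp$. Note that $\Pi^\perp$ has the same dimension as $\DD_r$. In suitable orthonormal bases, $\pi$ forgets the block $X_{22}\in\F^{a\times b}$ of
\[
X=\begin{pmatrix}X_{11}&X_{12}\\X_{21}&X_{22}\end{pmatrix},\qquad X_{11}\in\F^{r\times r}.
\]
If $X_{11}$ is invertible, then $X\in\DD_r$ if and only if $X_{22}=X_{21}X_{11}^{-1}X_{12}$. So almost every point of $\Pi^\perp$ has exactly one preimage in $\DD_r$.

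The chains $\pi_\#C$ and $\pi_\#(\DD_r\cap\mathbb B)$ have top dimension in $\Pi^\perp$, compact support and the same boundary. By the constancy theorem they are equal. The Jacobian of $\pi$ on a plane with normal space $P$ is $|\langle P,\Pi\rangle|$. Therefore the area formula gives
\[
\int_C\left|\left\langle(T_XC)^\perp,\Pi\right\rangle\right|\ \ge\ \vol\pi_\#(\DD_r\cap\mathbb B)\ =\ \int_{\DD_r\cap\mathbb B}\left|\left\langle(T_X\DD_r)^\perp,\Pi\right\rangle\right|.
\]
At a matrix $X$ of rank $r$, the normal space of $\DD_r$ is the product plane $\Hom(\ker X,(\operatorname{im}X)^\perp)$. Averaging over $\Pi$ and using \eqref{eq:N}, we obtain
\[
N_0\vol C\ \ge\ \int_CN\big((T_XC)^\perp\big)\ \ge\ N_0\vol(\DD_r\cap\mathbb B).\qedhere
\]
\end{proof}

\begin{thebibliography}{TTWW26}

\bibitem[BBLM22]{BBLM}
P.~Breiding, P.~B\"urgisser, A.~Lerario, and L.~Mathis.
\newblock The zonoid algebra, generalized mixed volumes, and random determinants.
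\newblock {\em Adv. Math.}, 402:108361, 2022.

\bibitem[BL20]{BL}
P.~B\"urgisser and A.~Lerario.
\newblock Probabilistic Schubert calculus.
\newblock {\em J. Reine Angew. Math.}, 760:1--58, 2020.

\bibitem[Bro66]{Bro}
J.~E. Brothers.
\newblock Integral geometry in homogeneous spaces.
\newblock {\em Trans. Amer. Math. Soc.}, 124:480--517, 1966.

\bibitem[Fed69]{Fed}
H.~Federer.
\newblock {\em Geometric measure theory}.
\newblock Springer, 1969.

\bibitem[Fed70]{Fed70}
H.~Federer.
\newblock The singular sets of area minimizing rectifiable currents with codimension one and of area minimizing flat chains modulo two with arbitrary codimension.
\newblock {\em Bull. Amer. Math. Soc.}, 76:767--771, 1970.

\bibitem[GG01]{GG}
D.~A. Grossman and W.~Gu.
\newblock Uniqueness of volume-minimizing submanifolds calibrated by the first Pontryagin form.
\newblock {\em Trans. Amer. Math. Soc.}, 353:4319--4332, 2001.

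\bibitem[GMM95]{GMM}
H.~Gluck, D.~Mackenzie, and F.~Morgan.
\newblock Volume-minimizing cycles in Grassmann manifolds.
\newblock {\em Duke Math. J.}, 79:335--404, 1995.

\bibitem[GMZ89]{GMZ}
H.~Gluck, F.~Morgan, and W.~Ziller.
\newblock Calibrated geometries in Grassmann manifolds.
\newblock {\em Comment. Math. Helv.}, 64:256--268, 1989.

\bibitem[HL82]{HL}
R.~Harvey and H.~B. Lawson.
\newblock Calibrated geometries.
\newblock {\em Acta Math.}, 148:47--157, 1982.

\bibitem[How93]{How}
R.~Howard.
\newblock The kinematic formula in Riemannian homogeneous spaces.
\newblock {\em Mem. Amer. Math. Soc.}, 106(509), 1993.

\bibitem[KL99]{KL}
M.~Kerckhove and G.~Lawlor.
\newblock A family of stratified area-minimizing cones.
\newblock {\em Duke Math. J.}, 96:401--424, 1999.

\bibitem[L\^e93]{Le}
H.~V. L\^e.
\newblock Application of integral geometry to minimal surfaces.
\newblock {\em Internat. J. Math.}, 4:89--111, 1993. arXiv:1401.5227.

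\bibitem[MS24]{MS}
L.~Mathis and M.~Stecconi.
\newblock Expectation of a random submanifold: the zonoid section.
\newblock {\em Ann. H. Lebesgue}, 7, 2024.

\bibitem[Nic16]{Nic}
L.~I. Nicolaescu.
\newblock A stochastic Gauss--Bonnet--Chern formula.
\newblock {\em Probab. Theory Related Fields}, 165:235--265, 2016.

\bibitem[TTWW26]{TTWW}
C.-J. Tsai, M.-P. Tsui, J.~Wan, and M.-T. Wang.
\newblock Stability and area-minimizing property of higher-dimensional helicoids.
\newblock arXiv:2609.11481, 2026.

\bibitem[Vit91]{Vit}
R.~A. Vitale.
\newblock Expected absolute random determinants and zonoids.
\newblock {\em Ann. Appl. Probab.}, 1:293--300, 1991.

\end{thebibliography}

\end{document}
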